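\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{\overline{tr}}}
\newcommand{\dv}{\operatorname{div}}

\title{Marked length spectrum rigidity for K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

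\begin{abstract}
We consider closed K\"ahler manifolds of negative curvature, in any dimension and with no pinching assumption. We show that two such metrics with the same marked length spectrum coincide as soon as their K\"ahler classes are close. The metrics themselves are not assumed to be close, and neither is assumed to be locally symmetric. Under the same cohomological hypothesis, longer closed geodesics force larger volume, and approximately equal lengths give derivative bounds close to $1$. In particular, the Burns--Katok conjecture holds among the negatively curved K\"ahler metrics on any ball quotient with $b_2=1$. The main tool is a purely Riemannian inequality, which comes from a family of volume-preserving deformations of the geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed Riemannian manifold with fundamental group $\Gamma$. For $\gamma\in\Gamma$, write $\LL_g(\gamma)$ for the least length of a loop in the free homotopy class of $\gamma$. The function $\LL_g$ is the \emph{marked length spectrum}. Burns and Katok conjectured that it determines a negatively curved metric up to isometry \cite{BK85}. A companion conjecture, due to Croke, predicts that $\LL_g\geq\LL_{g_0}$ implies $\Vol(g)\geq\Vol(g_0)$; see \cite[Conjecture 3.13]{CK03}.

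On surfaces, the first conjecture was proved by Otal and by Croke \cite{Ota90,Cro90}, and the second by Croke--Dairbekov \cite{CD04}. In higher dimensions, rigidity holds for conformal metrics, by an argument of Katok \cite{Kat88}. It also holds when one metric is locally symmetric, by Hamenst\"adt and Besson--Courtois--Gallot \cite{Ham99,BCG95}. Guillarmou--Lefeuvre proved both conjectures for metrics that are close in a $C^k$ topology, with stability estimates \cite{GL19,GKL22}. Butt obtained a stability estimate that does not require the metrics to be close, provided one of them is locally symmetric \cite{But25}.

This paper proves rigidity, volume comparison and stability for K\"ahler metrics. We assume neither symmetry nor closeness of the metrics. Closeness is required only of the K\"ahler classes, which lie in a finite-dimensional space.

To make this precise, let $(N,g_0)$ be a closed K\"ahler manifold of complex dimension $m$, with K\"ahler form $\omega_0$. Let $g$ be another K\"ahler metric on the same complex manifold, with K\"ahler form $\omega$. The $g_0$-harmonic representative of the class $[\omega]$ has constant trace. Its eigenvalues with respect to $\omega_0$ can therefore be written as
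\[
\kappa(1+s_1(x)),\ \dots,\ \kappa(1+s_m(x)),\qquad s_1+\dots+s_m=0,
\]
where $\kappa>0$ is a constant. We set
\[
\delta=\max_{x\in N}\ \max_j|s_j(x)|.
\]
Once $g_0$ is fixed, $\delta$ is a continuous function of the ray $\R_+[\omega]\subset H^{1,1}(N,\R)$. It vanishes exactly when $[\omega]$ is a multiple of $[\omega_0]$.

\begin{hyp}\label{hyp:class}
The K\"ahler manifold $(N,g_0)$ has complex dimension $m\geq2$ and sectional curvatures in $[-b^2,-a^2]$, where $0<a<b$. The metric $g$ is K\"ahler for the same complex structure, and
\[
\delta\leq\min\{c_m,\ a/b\}.
\]
Here $c_m>0$ is a constant depending only on $m$, which is fixed in the proofs below.
\end{hyp}

This hypothesis holds for \emph{every} K\"ahler metric whose class lies in a certain open cone around $[\omega_0]$. If $h^{1,1}(N)=1$, it holds for every K\"ahler metric on $N$.

\begin{introthm}\label{thm:rigid}
Assume Hypothesis \ref{hyp:class}, and suppose $g$ has negative curvature. If $\LL_g=\LL_{g_0}$, then $g=g_0$.
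\end{introthm}

Our second result is a quantitative version. Its pointwise form uses the following bounds.

\begin{hyp}\label{hyp:geom}
Both $g$ and $g_0$ have sectional curvatures in $[-b^2,-a^2]$. The metric $g_0$ has diameter at most $d_0$ and injectivity radius at least $i_0$.
\end{hyp}

Let $\mu$ denote the Liouville probability measure on the unit tangent bundle $T^1N$ of $g_0$.

\begin{introthm}\label{thm:stab}
Assume Hypothesis \ref{hyp:class}, and suppose $g$ has negative curvature. Let $0\leq\eps\leq1/2$, and suppose that $1-\eps\leq\LL_g/\LL_{g_0}\leq1+\eps$ on all nontrivial classes. Then
\begin{equation}\label{eq:L2}
\left|\frac{\Vol(g)}{\Vol(g_0)}-1\right|+\int_{T^1N}\big(\Vert v\Vert_g-1\big)^2\,d\mu\leq C_m\,\eps,
\end{equation}
where $C_m$ depends only on $m$. If Hypothesis \ref{hyp:geom} also holds, then for all $v\in TN$
\begin{equation}\label{eq:lip}
\big(1-C\eps^{\frac1{2m+2}}\big)\Vert v\Vert_{g_0}\leq\Vert v\Vert_g\leq\big(1+C\eps^{\frac1{2m+2}}\big)\Vert v\Vert_{g_0},
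\end{equation}
where $C=C(m,a,b,d_0,i_0)$.
\end{introthm}

The estimate \eqref{eq:lip} has the same form as the main estimate of \cite{But25}. Here the background metric need not be locally symmetric, the exponent depends only on the dimension, and no bound on the derivative of the curvature is needed.

Siu's strong rigidity theorem \cite{Siu80} lets us drop the assumption that the complex structures agree.

\begin{cor}\label{cor:b2}
Let $N$ be a compact quotient of the complex ball of dimension $m\geq2$ with $h^{1,1}(N)=1$, and let $g_0$ be any K\"ahler metric of negative curvature on $N$. Let $(M,g)$ be a closed K\"ahler manifold of negative curvature. If a homotopy equivalence $f:M\to N$ satisfies $\LL_{g_0}\circ f_*=\LL_g$, then $f$ is homotopic to an isometry.
\end{cor}

Theorems \ref{thm:rigid} and \ref{thm:stab} are proved together with the following volume estimate. It makes no assumption on the curvature of $g$.

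\begin{introthm}\label{thm:vol}
Assume Hypothesis \ref{hyp:class}. If $\LL_g\geq\LL_{g_0}$, then $\Vol(g)\geq\Vol(g_0)$, and equality holds only if $g=g_0$.
\end{introthm}

The marked length spectrum enters the proofs through one inequality, which holds for arbitrary Riemannian metrics.

\begin{introthm}\label{thm:flow}
Let $(N,g_0)$ be a closed Riemannian manifold with sectional curvatures in $[-b^2,-a^2]$, where $0<a<b$. Let $\sigma$ be a smooth field of $g_0$-symmetric positive definite endomorphisms of $TN$ with $\dv\sigma=0$. Suppose that at each point the ratio of any two eigenvalues of $\sigma$ is at most $\big(\frac{b+a}{b-a}\big)^2$. If $g$ is any Riemannian metric on $N$ with $\LL_g\geq\lambda\LL_{g_0}$, where $\lambda>0$, then
\[
\int_{T^1N}\Vert\sigma v\Vert_g\,d\mu\ \geq\ \lambda\int_{T^1N}g_0(\sigma v,v)\,d\mu.
\]
\end{introthm}

\begin{rem}
These results fall short of the two conjectures. Both metrics must be K\"ahler, and we do not know how to treat two K\"ahler classes that are far apart. The restriction on the classes is used for the eigenvalue condition in Theorem \ref{thm:flow} and to control error terms in Proposition \ref{prop:main}.
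\end{rem}

\begin{rem}
For $\sigma=I$, Theorem \ref{thm:flow} is the standard averaging inequality behind \cite{Kat88} and the energy estimate of Croke--Fathi \cite{CF90}. When $\delta=0$, our argument combines it with Lichnerowicz's observation that the energy of a holomorphic map is a cohomological quantity \cite{Lic70}. When $\delta>0$ this is not enough, because the Hodge index theorem points the wrong way. The fields $\sigma\neq I$ supply the missing term. Pairing a difference of metrics with divergence-free tensors is familiar from the linearized and local theory \cite{CDS00,GL19}. The averaging in Theorem \ref{thm:flow} was suggested by the work of Burago--Ivanov on flat tori and minimal fillings \cite{BI94,BI10}.
\end{rem}

\begin{rem}
Theorems \ref{thm:rigid}--\ref{thm:vol} apply to the negatively curved K\"ahler manifolds of Mostow--Siu and Deraux \cite{MS80,Der05}, which carry no locally symmetric metric. Moreover, whenever a K\"ahler class contains a negatively curved metric, it contains ones with arbitrarily weak pinching (Proposition \ref{prop:pinch}).
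\end{rem}

\subsection*{Outline}
In Section \ref{sec:vol} we prove Theorem \ref{thm:flow} and deduce the volume estimate, Theorem \ref{thm:vol}. In Section \ref{sec:der} we combine this with an inequality in the opposite direction to prove Theorems \ref{thm:rigid} and \ref{thm:stab}. In Section \ref{sec:surf} we prove Corollary \ref{cor:b2} and discuss examples.

\section{Volume estimate}\label{sec:vol}

Throughout, $n$ is the real dimension of $N$, and $\la\cdot,\cdot\ra$, $|\cdot|$, $\nabla$ refer to $g_0$.

\subsection*{Liouville measure}
We write $\E$ for the average over $N$ with respect to the volume of $g_0$, and $\tr=\frac1n\operatorname{tr}$ for the normalized trace. The average of $\la Av,v\ra$ over a unit sphere is $\tr A$. Hence every endomorphism field $A$ satisfies
\begin{equation}\label{eq:trace}
\int_{T^1N}\la Av,v\ra\,d\mu=\E\tr A.
\end{equation}

\subsection*{Outline of the proof of Theorem \ref{thm:vol}}
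We consider curves $c$ carrying a parallel unit vector field $v$ and satisfying $c'=\sigma v$. For $\sigma=I$ these are the geodesics. In general they are not, but we show that they still travel a distance of at least $\int\la c',v\ra\,dt$ in the universal cover. They also equidistribute when $\dv\sigma=0$. These two facts give Theorem \ref{thm:flow}. We then build $\sigma$ from the harmonic representative of $[\omega]$, so that the curves favor the directions in which $g$ is short on average.

\subsection{Curves with a parallel direction}
We need the following form of Kantorovich's inequality.

\begin{lem}\label{lem:kant}
Let $A$ be a symmetric endomorphism of a Euclidean space with eigenvalues in $[k,\rho^2k]$, where $k>0$ and $\rho\geq1$. Then $\la Av,v\ra\geq\frac{2\rho}{1+\rho^2}|Av|\,|v|$ for all $v$.
\end{lem}

\begin{proof}
Since $(A-k)(\rho^2k-A)\geq0$, we have
\[
(1+\rho^2)k\la Av,v\ra\geq|Av|^2+\rho^2k^2|v|^2\geq2\rho k|Av|\,|v|.\qedhere
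\]
\end{proof}

Define $\alpha\in(0,\pi/2)$ by
\[
\cos\alpha=\frac{2ab}{b^2+a^2},\qquad\sin\alpha=\frac{b^2-a^2}{b^2+a^2}.
\]
By Lemma \ref{lem:kant}, the angle between $v$ and $Av$ is at most $\alpha$ when $\rho=b/a$. It is at most $\frac\pi2-\alpha$ when $\rho=\frac{b+a}{b-a}$.

\begin{prop}\label{prop:progress}
Let $X$ be a complete simply connected manifold with sectional curvatures in $[-b^2,-a^2]$. Let $c:[0,T]\to X$ be a smooth regular curve, and let $v(t)$ be a parallel unit vector field along $c$. Suppose the angle between $c'(t)$ and $v(t)$ is always at most $\frac\pi2-\alpha$. Then
\[
d(c(0),c(T))\geq\int_0^T\la c'(t),v(t)\ra\,dt.
\]
\end{prop}

\begin{proof}
Both sides are unchanged by reparametrization, so we may assume $\la c',v\ra=1$. For $x\in X$, set
\[
\ell_t(x)=\la v(t),\exp_{c(t)}^{-1}x\ra.
\]
Since $X$ has nonpositive curvature, $\exp^{-1}_{c(t)}$ is $1$-Lipschitz, and so $|\nabla\ell_t|\leq1$. We claim that
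\begin{equation}\label{eq:nested}
\ell_t(x)=0\quad\Longrightarrow\quad\partial_t\ell_t(x)\leq-1.
\end{equation}

Let $z=\exp_{c(t)}^{-1}x$ and $r=|z|$. Write the Hessian of $\frac12d(\cdot,x)^2$ at $c(t)$ as $I+K$. The gradient of this function at $c(t)$ is $-z$, and $v$ is parallel. Therefore
\[
\partial_t\ell_t(x)=-\la(I+K)c',v\ra=-1-\la Kv,c'\ra.
\]
If $r=0$, then $K=0$ and \eqref{eq:nested} holds. Suppose $r>0$. By the Hessian comparison theorem, $Kz=0$, and the eigenvalues of $K$ on $z^\perp$ lie in $[\psi(ar),\psi(br)]$, where $\psi(s)=s\coth s-1$. The function
\[
\frac{\psi(s)}{s^2}=\sum_{k\geq1}\frac{2}{s^2+k^2\pi^2}
\]
is decreasing, so $\psi(br)\leq(b/a)^2\psi(ar)$. The condition $\ell_t(x)=0$ says precisely that $v\in z^\perp$. By Lemma \ref{lem:kant}, the angle between $Kv$ and $v$ is then at most $\alpha$. Hence the angle between $Kv$ and $c'$ is at most $\pi/2$. This proves \eqref{eq:nested}.

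It follows that for each $x$ the function $t\mapsto\ell_t(x)$ has at most one zero in $[0,T]$. It is positive before this zero and negative after it. Let $\theta(x)$ be the zero if there is one. Otherwise, let $\theta(x)=0$ if the function is negative and $\theta(x)=T$ if it is positive. Then $\{\theta>t\}=\{\ell_t>0\}$ for $0\leq t<T$, and $\{\theta<t\}=\{\ell_t<0\}$ for $0<t\leq T$. These sets are open, so $\theta$ is continuous. On $\{0<\theta<T\}$, the implicit function theorem shows that $\theta$ is smooth, with
\[
|\nabla\theta|=\frac{|\nabla\ell_t|}{|\partial_t\ell_t|}\leq1.
\]

Finally, $\theta(c(0))=0$ and $\theta(c(T))=T$. So the geodesic from $c(0)$ to $c(T)$ contains a subsegment along which $\theta$ goes from $0$ to $T$, with $0<\theta<T$ in its interior. This subsegment has length at least $T$.
\end{proof}

\subsection{Deforming the geodesic flow}
Let $\sigma$ be as in Theorem \ref{thm:flow}. Let $Z$ be the vector field on $T^1N$ whose value at $v$ is the horizontal lift of $\sigma v$, and let $\phi^t$ be its flow. An orbit of $\phi^t$ is a parallel unit vector field $v(t)$ along a curve $c(t)$ with $c'=\sigma v$.

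\begin{lem}\label{lem:inv}
The flow $\phi^t$ preserves $\mu$.
\end{lem}

\begin{proof}
Fix $p\in N$, and choose a local orthonormal frame $e_1,\dots,e_n$ with $\nabla e_i=0$ at $p$. Let $H_i$ be the horizontal lift of $e_i$ to $T^1N$. The flow of $H_i$ covers the flow of $e_i$ and acts on the fibers by parallel transport, which preserves the spherical measure. Thus $\dv H_i=\dv e_i$, which vanishes at $p$. Since $Z=\sum_i\la\sigma v,e_i\ra H_i$ and $\nabla_{e_i}\sigma$ is symmetric, at every $v\in T^1_pN$ we get
\[
\dv Z=\sum_i\la(\nabla_{e_i}\sigma)v,e_i\ra=\Big\la\sum_i(\nabla_{e_i}\sigma)e_i,\ v\Big\ra=\la\dv\sigma,v\ra=0.\qedhere
\]
\end{proof}

The next lemma is well known. The distances in it are measured in the universal cover $\tilde N$.

\begin{lem}\label{lem:coarse}
If $\LL_g\geq\lambda\LL_{g_0}$, there is $B>0$ such that $d_g(p,q)\geq\lambda\,d_{g_0}(p,q)-B$ for all $p,q\in\tilde N$.
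\end{lem}

\begin{proof}
Let $T=d_{g_0}(p,q)$. The geodesic flow of $g_0$ has the specification property \cite[Section 18.3]{KH95}. This gives a constant $B_1$, independent of $p$ and $q$, and an element $\gamma\in\Gamma$ with unit speed $g_0$-axis $\eta$, such that
\[
d_{g_0}(\eta(0),p)\leq1,\qquad d_{g_0}(\eta(T),q)\leq1,\qquad|\LL_{g_0}(\gamma)-T|\leq B_1.
\]
Then $d_{g_0}(\gamma p,q)\leq B_1+2$. The two metrics are bi-Lipschitz equivalent, so $d_g(\gamma p,q)\leq B_2$ for a constant $B_2$. Hence
\[
d_g(p,q)\geq d_g(p,\gamma p)-B_2\geq\LL_g(\gamma)-B_2\geq\lambda(T-B_1)-B_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By Lemma \ref{lem:kant}, the angle between $v$ and $\sigma v$ is at most $\frac\pi2-\alpha$. So Proposition \ref{prop:progress} applies to the lift $c$ of the footpoint curve of any orbit of $\phi^t$. Together with Lemma \ref{lem:coarse}, it gives
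\[
\int_0^T\Vert\sigma\phi^tv\Vert_g\,dt\ \geq\ d_g(c(0),c(T))\ \geq\ \lambda\int_0^T\la\sigma\phi^tv,\phi^tv\ra\,dt-B.
\]
Integrate over $T^1N$ using Lemma \ref{lem:inv}, divide by $T$, and let $T\to\infty$.
\end{proof}

\subsection{The K\"ahler class}\label{sec:class}
From now on we assume Hypothesis \ref{hyp:class}, so $n=2m$. We take $c_m\leq1/2$ and decrease it finitely many times. Unless stated otherwise, the constants $C$, and those implicit in $O(\cdot)$, depend only on $m$. They remain valid when $c_m$ is decreased.

Let $J$ be the complex structure. A real $(1,1)$-form can be written uniquely as $\la JA\,\cdot,\cdot\ra$, where $A$ is symmetric and commutes with $J$. The pointwise inner product of the forms associated to $A$ and $A'$ is $m\tr(AA')$. Let $G$ be the endomorphism associated to $\omega$, so that $g=\la G\,\cdot,\cdot\ra$. The harmonic representative of $[\omega]$ is associated to $\kappa(I+S)$, where $S$ is trace-free with complex eigenvalues $s_1,\dots,s_m$. Set
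\[
s(x)=\Vert S(x)\Vert\leq\delta,\qquad\nu=\E\tr(S^2).
\]
All norms of endomorphisms are operator norms. Note that $\nu\leq\E s^2\leq m\nu$ and $\nu\leq\delta^2$.

Replacing $g$ by $g/\kappa$ does not change $S$. \emph{Until the end of the proof of Proposition \ref{prop:main}, we assume $\kappa=1$.} We write
\[
\lambda=\inf_{\gamma\neq e}\frac{\LL_g(\gamma)}{\LL_{g_0}(\gamma)},\qquad
\Lambda=\sup_{\gamma\neq e}\frac{\LL_g(\gamma)}{\LL_{g_0}(\gamma)},\qquad
V=\frac{\Vol(g)}{\Vol(g_0)}.
\]

\begin{lem}\label{lem:hodge}
We have $\dv S=0$, and
\begin{equation}\label{eq:orth}
\E\tr G=1,\qquad\E\tr(GS)=\nu.
\end{equation}
Moreover,
\begin{equation}\label{eq:inter}
V=\frac{[\omega]^m}{[\omega_0]^m}=1-\frac m2\,\nu+O(\delta\nu),\qquad
\frac{[\omega_0]\cdot[\omega]^{m-1}}{[\omega_0]^m}=1-\frac{m-2}2\,\nu+O(\delta\nu).
\end{equation}
\end{lem}

\begin{proof}
The form $\beta=\la JS\,\cdot,\cdot\ra$ is harmonic, since $\omega_0$ and $\omega_0+\beta$ are. As $J$ is parallel, $d^*\beta=-\la J\dv S,\cdot\ra$, so $\dv S=0$. The form $\omega-\omega_0-\beta$ is exact, hence $L^2$-orthogonal to $\omega_0$ and to $\beta$. This gives \eqref{eq:orth}.

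The intersection numbers can be computed with $\omega_0+\beta$ in place of $\omega$. Let $e_k$ be the $k$-th elementary symmetric function of $s_1,\dots,s_m$. The two ratios in \eqref{eq:inter} are then
\[
\E\sum_{k=0}^me_k\qquad\text{and}\qquad\E\sum_{k=0}^m\frac{m-k}{m}\,e_k.
\]
Now use that $e_0=1$, $e_1=0$, $e_2=-\frac m2\tr(S^2)$, and $|e_k|\leq Cs^3$ for $k\geq3$.
\end{proof}

\subsection{Proof of the volume estimate}
We apply Theorem \ref{thm:flow} with $\sigma=I-S$. This field is positive definite and divergence-free. Since $\delta\leq a/b$, the ratio of its eigenvalues is at most $\frac{1+\delta}{1-\delta}\leq\frac{b+a}{b-a}$. As $\tr\sigma=1$, Theorem \ref{thm:flow} and \eqref{eq:trace} give
\begin{equation}\label{eq:hmean}
\int_{T^1N}h\,d\mu\geq\lambda,\qquad\text{where } h(v)=\Vert\sigma v\Vert_g.
\end{equation}
We have no pointwise control on $G$. Instead, all error terms will be bounded by
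\[
D=\int_{T^1N}(h-1)^2\,d\mu.
\]

\begin{prop}\label{prop:main}
If $c_m$ is small enough, then
\begin{enumerate}
\item $\nu\leq CD$;
\item $\int_{T^1N}(\Vert v\Vert_g-1)^2\,d\mu\leq CD$;
\item $\lambda\leq1-\frac12\nu-\frac13D$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P=\sigma G\sigma-I$ and $p(x)=\Vert P(x)\Vert$. Let $\eta(x)^2$ be the average of $(h-1)^2$ over $T^1_xN$, so that $\E\eta^2=D$. For a unit vector $v$,
\[
\la Pv,v\ra=h^2-1=2(h-1)+(h-1)^2.
\]
The average of $|\la Pv,v\ra|$ over the unit sphere is a norm on symmetric matrices, and all such norms are equivalent. Hence $p\leq C(\eta+\eta^2)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:ps}
\E(ps)\leq C\sqrt{D\nu}+C\delta D.
\end{equation}

We have $G=\sigma^{-1}(I+P)\sigma^{-1}$, and $S$ commutes with $\sigma$. Also $\sigma^{-2}=I+2S+O(s^2)$ and $\tr S=0$. So at each point
\begin{align}
\tr(GS)&=\tr\big((I+P)S\sigma^{-2}\big)=2\tr(S^2)+O(s^3+ps),\label{eq:GS}\\
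\tr(GS^2)&=\tr\big((I+P)S^2\sigma^{-2}\big)=\tr(S^2)+O(s^3+ps^2).\label{eq:GS2}
\end{align}
Average \eqref{eq:GS}, and use \eqref{eq:orth} and \eqref{eq:ps}. This gives
\[
\nu\leq C\delta\nu+C\sqrt{D\nu}+C\delta D,
\]
which implies (1) when $c_m$ is small. Returning to \eqref{eq:ps}, we obtain
\begin{equation}\label{eq:errors}
\E(s^2+ps)\leq CD.
\end{equation}

For (2), note that every unit vector $v$ satisfies
\[
(\Vert v\Vert_g-h(v))^2\leq\Vert Sv\Vert_g^2\leq s^2\Vert G\Vert\leq Cs^2(1+p).
\]
The integral of the right-hand side is at most $CD$ by \eqref{eq:errors}, and (2) follows from the triangle inequality.

For (3), we use \eqref{eq:trace}, \eqref{eq:orth}, \eqref{eq:GS2} and \eqref{eq:errors} to compute
\[
\int_{T^1N}h^2\,d\mu=\E\tr(G-2GS+GS^2)=1-\nu+O(\delta D).
\]
Together with \eqref{eq:hmean}, this yields
\[
D=\int_{T^1N}(h^2-2h+1)\,d\mu\leq2-2\lambda-\nu+C\delta D.
\]
Choosing $c_m$ so that $C\delta\leq1/3$ proves (3).
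\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
First suppose $\kappa=1$, with no assumption on $\lambda$. By \eqref{eq:inter},
\[
V^{1/n}=1-\tfrac14\nu+O(\delta\nu)\geq1-\tfrac12\nu
\]
when $c_m$ is small. Proposition \ref{prop:main} (3) then gives $V^{1/n}\geq\lambda+D/3$.

For general $\kappa$, apply this to $g/\kappa$. Both $V^{1/n}$ and $\lambda$ scale by $\kappa^{-1/2}$, so
\[
V^{1/n}\geq\lambda+\tfrac13\sqrt\kappa\,D,
\]
where $D$ is computed for $g/\kappa$. If $\LL_g\geq\LL_{g_0}$, then $\lambda\geq1$, and hence $V\geq1$. If also $V=1$, then $D=0$. By Proposition \ref{prop:main} (2), this means $g=\kappa g_0$, and $V=1$ forces $\kappa=1$.
\end{proof}

\section{Estimates for the identity map}\label{sec:der}

In this section we assume in addition that $g$ has negative curvature. We keep the notation of Section \ref{sec:class}.

\subsection{Reversing the roles of the metrics}
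Proposition \ref{prop:main} bounds $\lambda$ from above. The geodesic flow of $g$ provides a matching lower bound for $\Lambda$.

\begin{prop}\label{prop:gap}
Suppose $\kappa=1$. If $c_m$ is small enough, then
\[
\Lambda\geq1-\tfrac12\nu+O(\delta\nu)\qquad\text{and}\qquad\Lambda-\lambda\geq\tfrac14D.
\]
\end{prop}

\begin{proof}
We have $\LL_{g_0}\geq\Lambda^{-1}\LL_g$. Apply Theorem \ref{thm:flow} with $g$ as the background metric and $\sigma=I$. In this case the eigenvalue condition holds for any curvature bounds. Let $\mu_g$ be the Liouville probability measure of $g$. By Cauchy--Schwarz, and by \eqref{eq:trace} for the metric $g$,
\[
\Lambda^{-2}\leq\Big(\int\Vert w\Vert_{g_0}\,d\mu_g\Big)^2\leq\int\Vert w\Vert_{g_0}^2\,d\mu_g=\frac{[\omega_0]\cdot[\omega]^{m-1}}{[\omega]^m}.
\]
By \eqref{eq:inter}, the right-hand side equals $1+\nu+O(\delta\nu)$. This gives the first inequality.

By Proposition \ref{prop:main} (1), the error term $O(\delta\nu)$ in it is at most $D/12$ in absolute value when $c_m$ is small. Subtracting the inequality in Proposition \ref{prop:main} (3) gives the second.
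\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The metric $g/\kappa$ has $\Lambda=\lambda$, and hence $D=0$ by Proposition \ref{prop:gap}. Proposition \ref{prop:main} (2) gives $g=\kappa g_0$. Since $\LL_g=\LL_{g_0}$, we have $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}, estimate \eqref{eq:L2}]
Let $\lambda'$, $\Lambda'$, $V'$ and $D$ be the quantities associated to $g'=g/\kappa$. By Proposition \ref{prop:main} (3), $\lambda'\leq1$. Therefore
\[
\tfrac14D\leq\Lambda'-\lambda'\leq\frac{\Lambda'}{\lambda'}-1\leq\frac{1+\eps}{1-\eps}-1\leq4\eps.
\]
By Proposition \ref{prop:main} and \eqref{eq:inter}, it follows that $\nu\leq C\eps$ and that \eqref{eq:L2} holds for $g'$.

It remains to estimate $\kappa$. We have $\Lambda'\leq\lambda'+4\eps\leq1+4\eps$. Proposition \ref{prop:gap} gives $\Lambda'\geq1-C\nu$, which is at least $1-C\eps$, and also at least $1/2$ when $c_m$ is small. Since $\sqrt\kappa=\Lambda/\Lambda'$ and $|\Lambda-1|\leq\eps$, we conclude that $\kappa\leq9$ and $|\kappa-1|\leq C\eps$. Now \eqref{eq:L2} follows, because $\Vert v\Vert_g=\sqrt\kappa\,\Vert v\Vert_{g'}$ and $V=\kappa^mV'$.
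\end{proof}

\subsection{Lipschitz bound for $G$}
To pass from an integral estimate to a pointwise one, we need an a priori bound on the derivative of $G=g_0^{-1}g$.

\begin{lem}\label{lem:lip}
If $g$ and $g_0$ have sectional curvatures in $[-b^2,-a^2]$, then $\Vert G\Vert+\Vert\nabla G\Vert\leq C(m,a,b)$.
\end{lem}

\begin{proof}
The identity map $F:(N,g_0)\to(N,g)$ is holomorphic. The Ricci curvature of $g_0$ is at least $-(n-1)b^2$. The holomorphic bisectional curvature of $g$ is at most $-a^2$, since for unit vectors $X$ and $Y$
\[
R(X,JX,JY,Y)=R(X,Y,Y,X)+R(X,JY,JY,X)\leq-a^2\big(\Vert X\wedge Y\Vert_g^2+\Vert X\wedge JY\Vert_g^2\big)\leq-a^2.
\]
Yau's Schwarz lemma \cite{Yau78} says that a holomorphic map from a complete K\"ahler manifold with Ricci curvature at least $-k_1$ to one with bisectional curvature at most $-k_2<0$ satisfies $\Vert dF\Vert^2\leq C(m)k_1/k_2$. This bounds $\Vert G\Vert$.

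Now lift $F$ to the universal covers, which have infinite injectivity radius. By Jost--Karcher \cite{JK82}, each ball of radius $r(n,b)$ in either cover carries harmonic coordinates in which the metric is uniformly elliptic and uniformly bounded in $C^{1,1/2}$. Since $F$ is uniformly Lipschitz, it maps balls of a definite radius into such charts. A holomorphic map between K\"ahler manifolds is harmonic, so in these coordinates
\[
g_0^{ij}\,\partial_i\partial_jF^k=-g_0^{ij}\,\Gamma^k_{pq}(F)\,\partial_iF^p\,\partial_jF^q,
\]
where $\Gamma^k_{pq}$ are the Christoffel symbols of $g$. The right-hand side is bounded, so interior $L^p$ estimates bound $F$ in $C^{1,1/2}$. The right-hand side is then bounded in $C^{1/2}$, and the Schauder estimates bound $F$ in $C^{2,1/2}$. This bounds the first derivatives of $F^*g$, and hence $\nabla G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}, estimate \eqref{eq:lip}]
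Here the constants depend on $m,a,b,d_0,i_0$. For a unit vector $v$ we have $\la(G-I)v,v\ra=(\Vert v\Vert_g-1)(\Vert v\Vert_g+1)$. Since $G$ is bounded, \eqref{eq:L2} and the equivalence of norms give $\E\Vert G-I\Vert^2\leq C\eps$. By Bishop's inequality, $\Vol(g_0)\leq C$. Hence
\[
\int_N\Vert G-I\Vert^2\,d\mathrm{vol}_{g_0}\leq C\eps.
\]

Let $t$ be the maximum of $\Vert G-I\Vert$. By Lemma \ref{lem:lip}, we have $t\leq C$, and $\Vert G-I\Vert\geq t/2$ on a ball of radius $t/C'$, where $C'$ is chosen large enough that this radius is at most $i_0$. Since $g_0$ has nonpositive curvature, this ball has at least the Euclidean volume. Thus $t^{n+2}\leq C\eps$. Finally, $|\Vert v\Vert_g-1|\leq|\Vert v\Vert_g^2-1|\leq t$ for every $v\in T^1N$, which proves \eqref{eq:lip}.
\end{proof}

\section{Ball quotients and surfaces}\label{sec:surf}

\subsection{Homotopy equivalences}
Siu proved that a harmonic map between closed K\"ahler manifolds is holomorphic or antiholomorphic, provided it has real rank at least $4$ somewhere and the target has strongly negative curvature. He also showed that the complex hyperbolic metric has strongly negative curvature \cite{Siu80}.

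\begin{proof}[Proof of Corollary \ref{cor:b2}]
Both manifolds are closed and aspherical, so they have the same dimension, and $f$ has degree $\pm1$. Equip $N$ temporarily with its complex hyperbolic metric. By Eells--Sampson \cite{ES64}, $f$ is homotopic to a harmonic map $F$, which has full rank somewhere. By Siu's theorem, we may assume $F$ is holomorphic, after replacing the complex structure of $M$ by its negative if necessary. This replacement leaves $g$ K\"ahler.

The map $F$ is injective on homology, and a compact subvariety of a K\"ahler manifold is nonzero in homology. So $F$ has finite fibers. Being of degree one, it is biholomorphic.

Now $F_*g$ and $g_0$ are negatively curved K\"ahler metrics on $N$ with the same marked length spectrum. Since $h^{1,1}(N)=1$, we have $\delta=0$. Theorem \ref{thm:rigid} gives $F_*g=g_0$.
\end{proof}

The same argument works for any closed complex manifold $N$ that admits a strongly negative K\"ahler metric, provided $F_*g$ satisfies Hypothesis \ref{hyp:class}. It also transfers the estimates of Theorem \ref{thm:stab} to the map $F$.

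\subsection{Examples}
The fake projective planes are complex surfaces that are ball quotients with $b_2=1$ \cite{Mum79,PY07}. By Corollary \ref{cor:b2}, on each of them the marked length spectrum determines every negatively curved K\"ahler metric among all such metrics. We end by checking that the metrics covered by our theorems satisfy no uniform pinching condition.

\begin{prop}\label{prop:pinch}
Let $g_0$ be a K\"ahler metric of negative curvature on $N$, and let $u$ be a nonconstant smooth real function. There is $t_*\in(0,\infty)$ such that $\omega_t=\omega_0+t\,i\partial\bar\partial u$ is K\"ahler and negatively curved for $0\leq t<t_*$, and its extreme sectional curvatures $-b_t^2\leq-a_t^2$ satisfy $a_t/b_t\to0$ as $t\to t_*$. No two of these metrics have the same marked length spectrum.
\end{prop}

\begin{proof}
Let $[0,t_*)$ be the maximal interval on which $\omega_t$ is positive and negatively curved. Since $u$ is nonconstant and $N$ is compact, $i\partial\bar\partial u$ has a negative eigenvalue somewhere. So $t_*<\infty$.

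If $\omega_{t_*}$ is positive, then its largest sectional curvature is $0$. It is not flat, because $N$ carries a negatively curved metric. Hence $a_t/b_t\to0$.

Suppose instead that $\omega_{t_*}$ is degenerate somewhere. The Schwarz lemma, applied in both directions, gives $\omega_0\leq Cb_t^2\,\omega_t$ and $\omega_t\leq Ca_t^{-2}\omega_0$, with $C$ independent of $t$. The first inequality shows that $b_t\to\infty$. The second shows that $a_t$ is bounded, because all the $\omega_t$ have the same volume. Again $a_t/b_t\to0$.

The last assertion is Theorem \ref{thm:rigid} with $\delta=0$.
\end{proof}

\end{document}
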